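\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]

\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\OO}{\mathbb{O}}
\newcommand{\Aone}{\mathbb{A}^{1}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\DeclareMathOperator{\val}{val}

\begin{document}
\title{The theorem of de Franchis for generic hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A very general hypersurface of degree at least $3n+\sqrt{2n}$ in complex
projective $n$-space receives only finitely many non-constant rational maps
from any given variety, and contains no surface dominated by a product of
curves. The proof uses a genus bound, obtained by varying the equation, to
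control a sequence of degenerations of pointed hypersurfaces.
\end{abstract}

\maketitle

\section{Introduction}

The aim of this paper is to prove the finiteness theorem of de Franchis for
generic hypersurfaces in $\PP^{n}$ with a degree bound that is linear in $n$.
The classical theorem says that a curve of genus at least two receives only
finitely many non-constant maps from any given variety. Its extensions to
targets of general type \cite{KO} and to hyperbolic targets \cite{N} count
only \emph{dominant} maps. This restriction is necessary. If $C$ and $C'$ have
genus at least two, then $C\times C'$ is hyperbolic and all its subvarieties
are of general type, yet the maps $u\mapsto (u,v)$ form an infinite family. So
hyperbolicity, even in the optimal degree, does not decide the question for
hypersurfaces.

Here is the plan. Let $X_{F}$ be the hypersurface defined by a generic form
$F$ of degree $d$. Maps from a fixed curve to $X_{F}$ have bounded degree, and
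so the problem is to exclude maps
\begin{equation*}
f:C\times C'\rightarrow X_{F}
\end{equation*}
with two-dimensional image. The two curves may depend on $F$ and may have any
genus, so a lower bound for the genus gives no contradiction by itself. We use
a different feature of products: a function without zeros or poles on a
product of open curves has the form $a(u)b(v)$. Suppose that the image of $f$
misses about $3n$ hyperplanes and one hypersurface of degree about
$\sqrt{2n}$. Then this splitting forces their equations to satisfy many
algebraic relations. We shall reach that situation by degeneration, while
keeping the equations too general to satisfy the relations.

We begin with a degeneration
\begin{equation*}
\ell \cdot Q_{0}\cdots Q_{r}-tG=0,\qquad t\rightarrow 0.
\end{equation*}
The limit of $f$ can still meet the hypersurfaces $Q_{i}=0$, but only at
points where $G=0$. Such points are removed, one stratum at a time, by letting
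$G$ tend to a monomial in the $Q_{i}$. This device is due to Duval \cite{Du},
who built on the non-percolation method of Shiffman and Zaidenberg \cite{SZ}.
Huynh \cite{H} carried it out for entire curves in all dimensions. There it
leads to a quadratic degree bound, because a limit can fall inside one of the
hypersurfaces $Q_{i}=0$, and information is lost each time this happens.

We prevent this by making all our surfaces pass through a fixed point at which
the $Q_{i}$ take the value $1$. The equations are then no longer generic, but
they fill a subvariety of codimension at most $n-3$. (Riedl and Yang
\cite{RY} also trade a marked point against codimension, by means of linear
sections.) Dilations centered at the marked point show that this codimension
does not grow, however many degenerations we make. One danger remains: the
limit of a product may acquire rational curves and cease to be a product. Here
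we use the method of Clemens \cite{C1}, Ein \cite{E} and Voisin \cite{V1}. A
curve which deforms with the equations has a normal sheaf whose negativity is
controlled by the bundles of forms vanishing at a point. The resulting genus
bound gets worse by only one unit of degree for each unit of codimension, and
it excludes the rational curves.

Finiteness of all non-constant maps is known for targets with ample cotangent
bundle \cite{KSW}, \cite{NS}, but a smooth hypersurface of dimension at least
two has no symmetric differentials \cite{Sa}. A very general surface of degree
at least five in $\PP^{3}$ is not dominated by a product of curves, by the
Hodge-theoretic argument of Deligne \cite{De} and Schoen \cite{S}. That
argument uses the middle cohomology of $X_{F}$ and does not reach its proper
subvarieties. Voisin \cite{V2} shows that $X_{F}$ is not swept out by
varieties with few moduli, whereas our curves have unrestricted moduli. For
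arbitrary $n$, the best bound we can extract from earlier work comes from jet
differentials vanishing on an ample divisor, since these vanish on the jets of
the curves $f(u,\cdot )$. Their base locus is controlled in large degree by
Brotbek \cite{B}, and in degree of order $n^{4}$ by B\'{e}rczi and Kirwan
\cite{BK} combined with \cite{RY}. Guo, Hou and Xie \cite{GHX} have recently
proved that almost every $X_{F}$ is hyperbolic when $d\geq 2n-2$ and $n$ is
large. As explained above, this does not exclude products.

\subsection{Forms and their defect}

Varieties are irreducible and, unless we say otherwise, complex. Fix
$n\geq 3$ and let
\begin{equation*}
M^{k}=H^{0}\left( \mathcal{O}_{\PP^{n}}(k)\right) .
\end{equation*}
The \emph{locus} of a point of a $\Qbar$-variety, with coordinates in some
extension field, is the smallest closed $\Qbar$-subvariety containing it. The
point is then called a \emph{generic point} of its locus.

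\begin{definition}
The \emph{defect} of a tuple of non-zero forms $Q_{j}\in M^{d_{j}}$ is the
codimension of its locus in $\prod_{j}\PP(M^{d_{j}})$.
\end{definition}

A very general tuple has defect $0$, and omitting some of the forms does not
increase the defect. Additivity of transcendence degree gives the following
rule. If a tuple lies in a closed set of codimension at least $h$ which is
defined over a field of transcendence degree at most $\tau $ over
$\mathbb{Q}$, then
\begin{equation}
\mathrm{defect}\geq h-\tau .  \label{count}
\end{equation}

We write $o$ both for the vector $(1,0,\ldots ,0)$ and for the corresponding
point of $\PP^{n}$. A form $Q$ is \emph{normalized} if $Q(o)=1$. Normalized
tuples form an affine space, open in $\prod_{j}\PP(M^{d_{j}})$. Its
\emph{vertex} is the tuple $(X_{0}^{d_{j}})$.

\subsection{Product maps}

\begin{definition}
A \emph{product map} over an algebraically closed field is a morphism
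\begin{equation*}
f:C\times C'\rightarrow \PP^{n}
\end{equation*}
with two-dimensional image, where $C$ and $C'$ are smooth connected curves,
not necessarily complete.
\end{definition}

For any morphism $f$ to $\PP^{n}$ we denote the image by $|f|$ and its closure
by $Y_{f}$. We say that $f$ \emph{passes through} a point if that point lies
in $Y_{f}$.

\subsection{The Main Theorem}

We shall prove the following.

\begin{theorem}
\label{MT}Let $n\geq 3$ and $\gamma \geq 0$ be integers, and let $F\in M^{d}$
be a non-zero form of defect at most $\gamma $. Suppose that
\begin{equation*}
d\geq 3n+\sqrt{2n}+\gamma .
\end{equation*}

i) No product map has its image in $X_{F}$.

ii) For every variety $V$ there are only finitely many non-constant rational
maps $V\dashrightarrow X_{F}$.

iii) For all varieties $V$ and $V'$, every rational map
$V\times V'\dashrightarrow X_{F}$ factors through one of the two projections.
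\end{theorem}

The case $\gamma =0$ is that of a very general hypersurface. In general the
theorem places the exceptional hypersurfaces in a countable union of
subvarieties of codimension greater than $d-3n-\sqrt{2n}$. A hypersurface
containing a line violates ii). Every hypersurface of degree $d\leq 2n-3$
contains one, and in higher degree those which do have codimension $d-2n+3$.
So linear growth in $n$ is the best possible. We do not determine the exact
threshold: for very general hypersurfaces with $n\geq 4$, the range
$2n-2\leq d<3n+\sqrt{2n}$ is left open.

\subsection{Corollaries of the Main Theorem}

The first corollary says that the subvarieties of $X_{F}$ vary in moduli as
much as they can.

\begin{corollary}
\label{MC1}Let $F$ be as in Theorem \ref{MT}.

i) A given variety dominates only finitely many subvarieties of $X_{F}$ of
positive dimension.

ii) No subvariety of $X_{F}$ of positive dimension is dominated by a product
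of varieties of smaller dimension.

iii) The number of non-constant maps to $X_{F}$ from a smooth projective curve
of genus $g$ is bounded in terms of $F$ and $g$.
\end{corollary}

The second replaces $\PP^{n}$ by an arbitrary ambient variety.

\begin{corollary}
\label{MC2}Let $Z$ be a projective variety of dimension $n\geq 3$ and let
$\mathcal{L}$ be an ample, globally generated line bundle on $Z$. If
$d\geq 3n+\sqrt{2n}$, then assertions ii) and iii) of Theorem \ref{MT} hold
for a very general member of $|\mathcal{L}^{d}|$.
\end{corollary}

\subsection{Notation for degenerations}

Let
\begin{equation*}
\KK=\bigcup\nolimits_{m}\CC((t^{1/m}))
\end{equation*}
be the field of Puiseux series, with valuation $\val$, valuation ring $\OO$
and maximal ideal $\mathfrak{m}$. A point of $\PP^{n}(\KK)$ has a reduction in
$\PP^{n}(\CC)$, and a form $Q$ with coefficients in $\OO$ has a reduction
$\bar{Q}$.

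The fields $\CC$ and $\KK$ are algebraically closed and have the same
uncountable cardinality. So if a $\Qbar$-variety has one generic point with
coordinates in $\CC$ and another with coordinates in $\KK$, some
$\Qbar$-isomorphism $\CC\rightarrow \KK$ carries the first to the second. We
use such isomorphisms to \emph{transport} product maps from $\CC$ to $\KK$.
They fix the point $o$.

\section{Curves and forms of bounded defect}

\subsection{The genus bound}

Let $M_{\PP^{n}}^{k}$ be the bundle whose fiber at $x$ consists of the forms
of degree $k$ vanishing at $x$. The sheaf
\begin{equation}
M_{\PP^{n}}^{k}\otimes \mathcal{O}_{\PP^{n}}(1)  \label{gg}
\end{equation}
is globally generated \cite[Lemma 2.1]{C2}. Indeed it is generated by the
sections $(x_{i}X_{j}-x_{j}X_{i})\cdot P$ with $P\in M^{k-1}$.

For defect $0$, bounds of the following kind are due to Clemens \cite{C1} and,
in the logarithmic case, to Chen \cite{Ch} and to Pacienza and Rousseau
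\cite{PR}. We follow their method and keep track of the defect.

\begin{lemma}
\label{genus}Let $Q_{1},\ldots ,Q_{s}$ be non-zero forms of positive degrees
$d_{1},\ldots ,d_{s}$, with defect at most $c$. Let
$\phi :C\rightarrow \PP^{n}$ be a map of degree $e>0$ from a smooth projective
curve of genus $g$. Let $\Sigma \subset C$ be the union of the zero sets of
those $Q_{j}\circ \phi $ which are not identically zero. Then
\begin{equation*}
2g-2+\#\Sigma \geq \left( d_{1}+\ldots +d_{s}-2n-c\right) e.
\end{equation*}
\end{lemma}

\begin{proof}
Put $E=\bigoplus_{j}M^{d_{j}}$ and let $D_{j}\subset \PP^{n}\times E$ be the
$j$-th universal hypersurface. Locally over $\PP^{n}$ the equations of the
$D_{j}$ are part of a system of linear coordinates on the fiber $E$, so
$\sum D_{j}$ has simple normal crossings. Let $\mathcal{Z}$ be the
intersection of those $D_{j}$ for which $Q_{j}\circ \phi \equiv 0$ (the whole
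space if there are none), and let $D$ be the divisor cut on $\mathcal{Z}$ by
the others. Then
\begin{equation*}
\psi =\left( \phi ,(Q_{j})\right) :C\rightarrow \mathcal{Z}
\end{equation*}
satisfies $\psi ^{-1}(D)=\Sigma $. Define $\mathcal{N}$ by the exact sequence
\begin{equation*}
0\rightarrow T_{C}(-\Sigma )\rightarrow \psi ^{*}T_{\mathcal{Z}}(-\log D)
\rightarrow \mathcal{N}\rightarrow 0.
\end{equation*}
It has rank at most $n-1+\dim E$. By adjunction its degree, torsion included,
is
\begin{equation}
\deg \mathcal{N}=\left( n+1-\sum\nolimits_{j}d_{j}\right) e+2g-2+\#\Sigma .
\label{degN}
\end{equation}
Projection to $E$ induces a map
$\mathcal{N}\rightarrow E\otimes \mathcal{O}_{C}$.

We use two kinds of global sections of $\mathcal{N}$. First, the group
$GL(n+1)\times (\CC^{*})^{s}$ acts on $\PP^{n}\times E$ by changing
coordinates and scaling the forms. It preserves each $D_{j}$, so its Lie
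algebra gives sections of $T_{\mathcal{Z}}(-\log D)$ and hence of
$\mathcal{N}$.

Second, $(C,\Sigma ,\psi )$ is defined over a finitely generated extension of
$\Qbar$. It is therefore the fiber, at a generic point $b$ of a smooth
$\Qbar$-variety $B$, of a family
\begin{equation*}
\Psi :\mathcal{C}\rightarrow \mathcal{Z}
\end{equation*}
covering a map $B\rightarrow E$. Here $\mathcal{C}/B$ is smooth and
$\Psi ^{-1}(D)$ is supported on disjoint sections. The logarithmic
differential of $\Psi $ induces a map
$T_{b}B\otimes \mathcal{O}_{C}\rightarrow \mathcal{N}$. By generic smoothness,
the differential of $B\rightarrow \prod_{j}\PP(M^{d_{j}})$ at $b$ has image of
codimension at most $c$.

Let $\mathcal{R}\subseteq \mathcal{N}$ be the subsheaf generated by global
sections, so that $\deg \mathcal{R}\geq 0$. The sections coming from $T_{b}B$
and from the scalings span a subspace of $E$ of codimension at most $c$. Hence
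\begin{equation*}
\operatorname{rank}\left( \mathcal{N}/\mathcal{R}\right) \leq n-1+c.
\end{equation*}

The vertical vectors in $\bigoplus_{j}M_{\PP^{n}}^{d_{j}}$ annihilate the
local equations of all the $D_{j}$. So there is a map
\begin{equation}
\bigoplus\nolimits_{j}\phi ^{*}M_{\PP^{n}}^{d_{j}}\rightarrow
\mathcal{N}/\mathcal{R}.  \label{vert}
\end{equation}
It is surjective off $\Sigma $. Indeed, take a tangent vector to
$\mathcal{Z}$ at a point $(x,(Q_{j}))$ outside $D$. Subtracting a vector
coming from $GL(n+1)$, we may assume that it is vertical, equal to
$(\dot{Q}_{j})$. Then $\dot{Q}_{j}(x)=0$ for the indices defining
$\mathcal{Z}$. For the other indices $Q_{j}(x)\neq 0$, and we achieve
$\dot{Q}_{j}(x)=0$ by subtracting scalings.

By (\ref{gg}) and (\ref{vert}), the sheaf
$(\mathcal{N}/\mathcal{R})\otimes \phi ^{*}\mathcal{O}(1)$ is generically
generated by global sections, so it has non-negative degree. Therefore
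\begin{equation*}
\deg \mathcal{N}\geq \deg \left( \mathcal{N}/\mathcal{R}\right)
\geq -(n-1+c)e.
\end{equation*}
Comparison with (\ref{degN}) gives the lemma.
\end{proof}

\subsection{Consequences for hyperplanes}

\begin{lemma}
\label{hyp}Let $d\geq r\geq 2n+c+1$. Let $L_{1},\ldots ,L_{r}\in M^{1}$ and
$G\in M^{d}$ be non-zero forms which together have defect at most $c$.

i) For any $x,x'\in \PP^{n}$, equal or not, some $L_{i}$ vanishes at neither
of them.

ii) Let $\phi :\Aone\rightarrow \PP^{n}$ be a morphism whose extension to
$\PP^{1}$ has degree $e>0$. Then there are more than $e$ points of $\Aone$ at
which $G\circ \phi $ is non-zero and some $L_{i}\circ \phi \not\equiv 0$
vanishes.
\end{lemma}

\begin{proof}
i) Otherwise each $L_{i}$ satisfies the non-trivial condition
$L(x)L(x')=0$. Then (\ref{count}) gives $c\geq r-2n$.

ii) Lemma \ref{genus}, applied to $G$ alone, shows that
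$G\circ \phi \not\equiv 0$. Let $\nu $ be the number of points in question,
and apply Lemma \ref{genus} to the whole tuple. Counting the zeros of
$G\circ \phi $ and the point at infinity, we have
$\#\Sigma \leq \nu +de+1$. So
\begin{equation*}
\nu -1\geq (r-2n-c)e\geq e. \qedhere
\end{equation*}
\end{proof}

\section{Limits of product maps}

\subsection{Products and affine lines}

The limits we need are those for which Hurwitz's theorem on zeros holds.

\begin{definition}
Let $f$ be a product map over $\KK$. A morphism $f_{0}$ from a complex variety
to $\PP^{n}$ is a \emph{limit} of $f$ if:

i) every point of $|f_{0}|$ is the reduction of a point of $|f|$;

ii) for every form $Q$ over $\OO$ with $\bar{Q}\circ f_{0}\not\equiv 0$, every
zero of $\bar{Q}$ on $|f_{0}|$ is the reduction of a zero of $Q$ on $|f|$.
\end{definition}

\begin{lemma}
\label{limit}Let $f$ be a product map over $\KK$ and let $y$ be the reduction
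of a point of $Y_{f}$. Then $f$ has a limit which is either a product map
passing through $y$ or a non-constant morphism $\Aone\rightarrow \PP^{n}$.
\end{lemma}

\begin{proof}
The map $f:C\times C'\rightarrow \PP^{n}$ is defined over the fraction field
of some $R=\CC[[t^{1/m}]]$. We replace $m$ by a multiple whenever necessary.

We first choose models of the two curves. The closure of $Y_{f}$ in
$\PP_{R}^{n}$ has a special fiber of pure dimension two. Let $Y_{0}$ be a
component of this fiber containing $y$. Choose a valuation $w$ of
$\KK(C\times C')$ dominating the local ring of the closure at the generic
point of $Y_{0}$. It extends the valuation of $\KK$, and its residue field
contains $\CC(Y_{0})$. Since $\KK(C\times C')$ has transcendence degree one
over $\KK(C)$, the corresponding extension of residue fields has transcendence
degree at most one. So some $\theta \in \KK(C)$ has a residue which is
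transcendental over $\CC$.

Normalize $\operatorname{Spec}R[\theta ]$ in the function field of $C$. By
Abhyankar's lemma, the special fiber is generically reduced once $m$ is
sufficiently divisible. The center of $w$ is one of its generic points. A
small enough neighborhood $\mathcal{C}$ of that point is smooth over $R$, has
irreducible special fiber $C_{0}$, and has an open subset of $C$ as its
generic fiber. Construct $\mathcal{C}'$ and $C_{0}'$ in the same way. Then $w$
has a center on the regular scheme
\begin{equation*}
\mathcal{U}=\mathcal{C}\times _{R}\mathcal{C}'.
\end{equation*}
The map $f$ extends to $\mathcal{U}$ outside its indeterminacy locus $\Xi $,
which is a closed subset of $C_{0}\times C_{0}'$ of dimension at most one. At
a closed point of $C_{0}\times C_{0}'$ the completed local ring of
$\mathcal{U}$ is $R[[z,z']]$, and values $z,z'\in \mathfrak{m}$ give
$\KK$-points of $C\times C'$.

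Suppose that $\Xi $ is empty, and let $f_{0}$ be the restriction of the
extended map to $C_{0}\times C_{0}'$. It sends the center of $w$ to the
generic point of $Y_{0}$, so it is a product map passing through $y$.
Property i) of a limit is clear. For ii), expand $Q\circ f$ in $R[[z,z']]$ at
a zero of $\bar{Q}\circ f_{0}$, and restrict to a general line $z'=az$ with
$a\in \CC$. We obtain an element of $R[[z]]$ whose reduction is non-zero and
vanishes at the origin. By Weierstrass preparation it has a root in
$\mathfrak{m}$, as required.

Now suppose that $\Xi $ is not empty, and take a general point $p$ of one of
its components. Of the two fibers of $C_{0}\times C_{0}'$ through $p$, at most
one lies in $\Xi $. We may assume that the fiber $z'=0$ does not. Write $f$
near $p$ by means of $n+1$ elements of $\mathcal{O}_{\mathcal{U},p}$ without
common factor; their common zero locus is $\Xi $. Setting $z'=0$ gives
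non-units
\begin{equation*}
g_{0},\ldots ,g_{n}\in R[[z]]
\end{equation*}
which have no common root in $\mathfrak{m}$ and do not all reduce to zero.
After a constant linear change of coordinates, none of them reduces to zero.
Weierstrass preparation then gives
\begin{equation*}
g_{i}=(\text{unit})\cdot \prod\nolimits_{j}(z-z_{ij}),\qquad
z_{ij}\in \mathfrak{m},
\end{equation*}
where no product is empty. The function
\begin{equation*}
h(z)=\min\nolimits_{i}\val g_{i}(z)
\end{equation*}
is finite and positive on $\mathfrak{m}$. If $z^{*}$ is one of the $z_{ij}$
nearest to $z$, then $\val(z^{*}-z_{ij})\geq \val(z-z_{ij})$ for all $i,j$,
and so $h(z^{*})\geq h(z)$. Hence $h$ attains a maximum $\mu >0$ at some
$z_{0}\in \mathfrak{m}$. For $s\geq 0$ put
\begin{equation*}
\lambda _{i}(s)=\sum\nolimits_{j}\min \left\{ s,\val(z_{0}-z_{ij})\right\} .
\end{equation*}
The function $\min_{i}\lambda _{i}$ is continuous and non-decreasing, vanishes
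at $0$, and equals $\mu $ for large $s$. Let $s_{0}$ be the first point at
which it equals $\mu $. This is a positive rational number. The series
\begin{equation}
t^{-\mu }g_{i}\left( z_{0}+t^{s_{0}}\zeta \right)  \label{zoom}
\end{equation}
have coefficients in $\OO$ and reduce to polynomials $\phi _{i}(\zeta )$. By
the maximality of $\mu $, these polynomials have no common zero.

If $\lambda _{i}(s_{0})=\mu $, then $\phi _{i}$ is non-zero and its degree is
the number of $j$ with $\val(z_{0}-z_{ij})\geq s_{0}$. This number is the
slope of $\lambda _{i}$ just to the left of $s_{0}$. By the choice of $s_{0}$
it is positive for at least one such $i$. Thus
\begin{equation*}
\phi =(\phi _{0}:\ldots :\phi _{n}):\Aone\rightarrow \PP^{n}
\end{equation*}
is a non-constant morphism. Evaluating (\ref{zoom}) at $\zeta \in \CC$ gives
property i). For ii), substitute (\ref{zoom}) into $Q$, expand about a zero of
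$\bar{Q}\circ \phi $, and apply Weierstrass preparation as before.
\end{proof}

\subsection{Degenerations which preserve the codimension}

The next lemma allows us to degenerate equations which are not generic.

\begin{lemma}
\label{arc}Let $A$ and $A'$ be affine spaces over $\Qbar$, let
\begin{equation*}
\Phi :A\times \Aone\rightarrow A'
\end{equation*}
be a morphism which is smooth where the last coordinate $t$ is non-zero, and
let $W\subseteq A'$ be a closed subvariety of codimension at most $c$. Suppose
that some $a^{*}\in A(\Qbar)$ satisfies $\Phi (a^{*},t)\in W$ for all $t$.
Then there is a point $a\in A(\OO)$ such that $\Phi (a,t)\in A'(\KK)$ is a
generic point of $W$ and the locus of $\bar{a}$ has codimension at most $c$ in
$A$.
\end{lemma}

\begin{proof}
By smoothness, every component of $\Phi ^{-1}(W)\cap \{t\neq 0\}$ dominates
$W$ and has codimension at most $c$. Let $\mathcal{W}$ be the closure of a
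component containing all the points $(a^{*},t)$ with $t\neq 0$. Then
$\mathcal{W}\cap \{t=0\}$ contains $(a^{*},0)$, so it is not empty. Any
component $W_{0}$ of it is a divisor on $\mathcal{W}$, and therefore has
codimension at most $c$ in $A$.

Take a divisor over $W_{0}$ in the normalization of $\mathcal{W}$. The
completion of its local ring is $\kappa [[\pi ]]$, where $\kappa $ is a finite
extension of $\Qbar(W_{0})$. Embed $\kappa $ in $\CC$ over $\Qbar$, and change
the uniformizer of $\CC[[\pi ]]$ so that $t=\pi ^{m}$. This embeds
$\Qbar(\mathcal{W})$ in $\KK$. The images of the coordinates of $A$ give the
point $a$, and $\bar{a}$ is a generic point of $W_{0}$.
\end{proof}

\section{From a hypersurface to the complement of an arrangement}

\subsection{Admissible configurations, first reduction}

Let $F$ be as in Theorem \ref{MT}, and put
\begin{equation}
c=n-3+\gamma ,\qquad r=2n+c+1,\qquad q=d-r-1.  \label{numbers}
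\end{equation}
The hypothesis on $d$ says that $q\geq \sqrt{2n}+1$, so that
\begin{equation}
\binom{q}{2}\geq n.  \label{qbig}
\end{equation}
We consider normalized tuples
\begin{equation*}
\mathbf{Q}=(Q_{0},Q_{1},\ldots ,Q_{r}),\qquad Q_{0}\in M^{q},\quad
Q_{1},\ldots ,Q_{r}\in M^{1}.
\end{equation*}

\begin{definition}
An \emph{admissible configuration} $(\mathbf{Q},G,f)$ consists of such a
tuple, a normalized form $G\in M^{d}$, and a product map $f$ passing through
$o$, subject to two conditions:

i) $(\mathbf{Q},G)$ has defect at most $c$;

ii) every zero of $Q_{0}\cdots Q_{r}$ on $|f|$ is a zero of $G$.
\end{definition}

\begin{lemma}
\label{first}If some product map has its image in $X_{F}$, then an admissible
configuration exists.
\end{lemma}

\begin{proof}
Let $f$ be such a map, and let $k\subset \CC$ be a countable algebraically
closed field over which $F$ and $f$ are defined. The set
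\begin{equation}
\Gamma =\left\{ g\in GL(n+1):g(o)\in Y_{f}\right\}  \label{Gamma}
\end{equation}
is irreducible of codimension $n-2$. Choose
$(\sigma ,g)\in \CC^{*}\times \Gamma $ generic over $k$, and put
$F'=\sigma F\circ g$. Then $g^{-1}\circ f$ is a product map to $X_{F'}$
passing through $o$. The pairs $(F',g)$ and $(\sigma F,g)$ generate the same
field, whose transcendence degree is at least
\begin{equation*}
\left( \dim M^{d}-\gamma \right) +(n+1)^{2}-(n-2).
\end{equation*}
So the locus $W$ of $F'$ has dimension at least $\dim M^{d}-\gamma -(n-2)$.
It therefore has codimension at most $c$ in the hyperplane $A'\subset M^{d}$
of forms vanishing at $o$. Specializing $\sigma $ shows that $0\in W$.

Let $A$ be the affine space of triples $(\ell ,\mathbf{Q},G)$, where $\ell $
is a linear form vanishing at $o$ and $(\mathbf{Q},G)$ is normalized. Define
$\Phi :A\times \Aone\rightarrow A'$ by
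\begin{equation}
\Phi =(\ell +tX_{0})\,Q_{0}\cdots Q_{r}-tG.  \label{Phi1}
\end{equation}
For $t\neq 0$ we can solve for $G$, so $\Phi $ is smooth there. If $\ell =0$
and $(\mathbf{Q},G)$ is the vertex, then $\Phi =0$ for all $t$. Lemma
\ref{arc} therefore gives a triple $(\ell ,\mathbf{Q},G)$ over $\OO$ such that
(\ref{Phi1}) is a generic point of $W$ and $(\bar{\mathbf{Q}},\bar{G})$ has
defect at most $c$.

Transport $g^{-1}\circ f$ to a product map over $\KK$ with image in the
hypersurface defined by (\ref{Phi1}). On this hypersurface every zero of a
$Q_{i}$ is a zero of $G$. Let $f_{0}$ be the limit given by Lemma \ref{limit}
with $y=o$. Whenever $\bar{Q}_{i}\circ f_{0}\not\equiv 0$, every zero of
$\bar{Q}_{i}$ on $|f_{0}|$ is a zero of $\bar{G}$. By Lemma \ref{hyp}ii),
$f_{0}$ cannot be a non-constant map from $\Aone$. So it is a product map
passing through $o$. Since $\bar{Q}_{i}(o)=1$, no $\bar{Q}_{i}\circ f_{0}$ is
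identically zero. Thus $(\bar{\mathbf{Q}},\bar{G},f_{0})$ is admissible.
\end{proof}

\subsection{Removing the zeros}

We now move $G$ toward monomials in the $Q_{i}$, as in \cite{Du} and \cite{H}.

\begin{lemma}
\label{remove}If an admissible configuration exists, then there is one in
which $Q_{0}\cdots Q_{r}$ has no zero on $|f|$.
\end{lemma}

\begin{proof}
Given an admissible configuration, put
\begin{equation*}
I(x)=\left\{ i:Q_{i}(x)=0\right\} \subseteq \{0,\ldots ,r\},
\end{equation*}
and let $\mathcal{S}$ be the collection of those subsets of
$\{0,\ldots ,r\}$ which contain a non-empty $I(x)$ with $x\in |f|$. Choose the
configuration so that $\mathcal{S}$ has as few members as possible. We must
show that $\mathcal{S}$ is empty.

Suppose not, and let $J$ be a minimal member. It has the form $I(x)$, so by
Lemma \ref{hyp}i) it omits some index $k\geq 1$. Put
\begin{equation*}
\Pi =Q_{k}^{a}\prod\nolimits_{i\notin J}Q_{i},
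\end{equation*}
where $a>0$ is chosen to make the degree equal to $d$.

Substitute $(X_{0},\sigma X_{1},\ldots ,\sigma X_{n})$ in all the forms, with
$\sigma $ transcendental over their coefficients, and move $f$ accordingly.
This does not change $\mathcal{S}$. The locus $W$ of the new tuple
$(\mathbf{Q},G)$ contains the old tuple (take $\sigma =1$) and the vertex
(take $\sigma =0$). In particular it has codimension at most $c$. Consider the
map
\begin{equation*}
\Phi (\mathbf{Q},G,t)=\left( \mathbf{Q},\,(1-t)\Pi +tG\right)
\end{equation*}
on the space of normalized tuples. It is an isomorphism for each $t\neq 0$,
and it fixes the vertex for all $t$. Apply Lemma \ref{arc} and transport the
configuration to $\KK$.

Changing notation, we obtain a normalized tuple $(\mathbf{Q},G)$ over $\OO$
whose reduction has defect at most $c$, and a product map $f$ over $\KK$
passing through $o$. Every $\tilde{x}\in |f|$ with
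$I(\tilde{x})\neq \emptyset $ satisfies
\begin{equation}
I(\tilde{x})\in \mathcal{S},\qquad (1-t)\Pi (\tilde{x})+tG(\tilde{x})=0.
\label{upstairs}
\end{equation}
If $I(\tilde{x})\not\subseteq J$, then $\Pi (\tilde{x})=0$ and hence
$G(\tilde{x})=0$. Otherwise $I(\tilde{x})=J$, by the minimality of $J$.

Let $f_{0}$ be the limit given by Lemma \ref{limit} with $y=o$. Write
$\bar{I}(x)$ for the set of $i$ with $\bar{Q}_{i}(x)=0$. Suppose that
$\bar{Q}_{i}\circ f_{0}\not\equiv 0$ and that $x\in |f_{0}|$ is a zero of
$\bar{Q}_{i}$. Then $x$ is the reduction of a point $\tilde{x}\in |f|$ with
$i\in I(\tilde{x})$. From (\ref{upstairs}) and the alternative following it we
get:
\begin{enumerate}
\item[(a)] if $i\notin J$, then $\bar{G}(x)=0$;

\item[(b)] if $\bar{G}(x)\neq 0$, then $J\subseteq \bar{I}(x)$;

\item[(c)] $\bar{\Pi}(x)=0$ and $\bar{I}(x)\in \mathcal{S}$.
\end{enumerate}

Assume first that $f_{0}$ is a map from $\Aone$ of degree $e>0$. By Lemma
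\ref{hyp}ii) there are more than $e$ points of $\Aone$ at which
$\bar{G}\circ f_{0}$ is non-zero and some $\bar{Q}_{j}\circ f_{0}\not\equiv 0$
with $j\geq 1$ vanishes. Fix an index $j$ which occurs in this way. By (a) it
lies in $J$. By (b), $\bar{Q}_{j}\circ f_{0}$ then vanishes at all of these
points. This is impossible, because $\bar{Q}_{j}$ is linear.

So $f_{0}$ is a product map passing through $o$, and no
$\bar{Q}_{i}\circ f_{0}$ is identically zero. Let $x\in |f_{0}|$ have
$\bar{I}(x)\neq \emptyset $. By (c), $\bar{I}(x)$ belongs to $\mathcal{S}$ and
contains an index outside $J$. Applying (a) to that index gives
$\bar{G}(x)=0$. Thus $(\bar{\mathbf{Q}},\bar{G},f_{0})$ is admissible, and its
collection of subsets is contained in $\mathcal{S}-\{J\}$. This contradicts
the choice of the configuration.
\end{proof}

\section{Products in the complement of an arrangement}

\subsection{The multiplication}

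We keep the numbers (\ref{numbers}). By Lemmas \ref{first} and \ref{remove},
Theorem \ref{MT}i) is a consequence of the following.

\begin{lemma}
\label{last}Let $\mathbf{Q}$ be a normalized tuple of defect at most $c$, and
let $f$ be a product map passing through $o$. Then $Q_{0}\cdots Q_{r}$ has a
zero on $|f|$.
\end{lemma}

\begin{proof}
Suppose that it has none. We first arrange that $o\in |f|$. The irreducible
set $\Gamma $ defined as in (\ref{Gamma}) contains the identity. Choose
$g\in \Gamma $ generic over a countable algebraically closed field of
definition of $\mathbf{Q}$ and $f$, so that $g(o)\in |f|$. Replace $f$ by
$g^{-1}\circ f$ and $Q_{i}$ by $(Q_{i}\circ g)/Q_{i}(g(o))$. The new tuple
specializes to the old one, so its defect is still at most $c$.

Lift $f$ to a morphism $\hat{f}:C\times C'\rightarrow \CC^{n+1}$ by requiring
$Q_{1}\circ \hat{f}=1$. Then $\hat{f}(u_{0},v_{0})=o$ for some
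$(u_{0},v_{0})$. By Rosenlicht's lemma \cite{R}, an invertible regular
function on a product of two varieties is a product of invertible functions on
the factors. Hence
\begin{equation}
Q_{i}\bigl(\hat{f}(u,v)\bigr)=Q_{i}\bigl(\hat{f}(u,v_{0})\bigr)\cdot
Q_{i}\bigl(\hat{f}(u_{0},v)\bigr),\qquad 0\leq i\leq r.  \label{split}
\end{equation}
Let $U$ and $U'$ be the subspaces of $\CC^{n+1}$ spanned by
$\hat{f}(C\times \{v_{0}\})$ and by $\hat{f}(\{u_{0}\}\times C')$. Both
contain $o$. By Lemma \ref{hyp}i), the linear map
$(Q_{1},\ldots ,Q_{r}):\CC^{n+1}\rightarrow \CC^{r}$ is injective. So by
(\ref{split}) there is a unique bilinear map
\begin{equation*}
\ast :U\times U'\rightarrow \CC^{n+1}
\end{equation*}
such that
\begin{equation}
Q_{i}(x\ast x')=Q_{i}(x)\,Q_{i}(x'),\qquad 1\leq i\leq r.  \label{mult}
\end{equation}
It satisfies $x\ast o=x$, $o\ast x'=x'$ and
\begin{equation*}
\hat{f}(u,v)=\hat{f}(u,v_{0})\ast \hat{f}(u_{0},v).
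\end{equation*}
Since $Y_{f}$ is a surface, $U$ and $U'$ have dimension at least two. By
(\ref{mult}) and Lemma \ref{hyp}i),
\begin{equation}
x\ast x'\neq 0\quad \text{whenever }x\neq 0\text{ and }x'\neq 0.
\label{nzd}
\end{equation}

Choose subspaces $U_{1}\subseteq U$ and $U_{1}'\subseteq U'$ containing $o$,
of dimensions $k+1$ and $2$. They depend on $k(n-k)$ and $n-1$ parameters, and
the restriction of $\ast $ to them is determined by $k$ further vectors. So
$(U_{1},U_{1}',\ast )$ is defined over a field of transcendence degree at most
\begin{equation*}
\tau _{k}=k(n-k)+(n-1)+k(n+1).
\end{equation*}
In particular $\tau _{1}=3n-1$ and $\tau _{2}=5n-3$.

A linear form satisfying (\ref{mult}) on $U_{1}\times U_{1}'$ vanishes at some
non-zero $x'\in U_{1}'$, and hence on $U_{1}\ast x'$. By (\ref{nzd}) this last
space has dimension $k+1$, while $[x']$ moves in a projective line. Therefore
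the normalized linear forms satisfying (\ref{mult}) on $U_{1}\times U_{1}'$
form a closed set of codimension at least $k$. (This is the usual count for a
$1$-generic matrix \cite{Ei}.)

If $\dim U\geq 3$ we may take $k=2$. Then (\ref{count}) and (\ref{numbers})
give
\begin{equation*}
c\geq 2r-(5n-3)=2c-n+5\geq c+2,
\end{equation*}
which is absurd. So $\dim U=2$, and by symmetry $\dim U'=2$.

We now take $k=1$ and bring in the form $Q_{0}$. The multiples of the vectors
$\hat{f}(u,v_{0})$ are dense in $U$, and similarly for $U'$. So (\ref{split})
and homogeneity give
\begin{equation}
Q_{0}(x\ast x')=Q_{0}(x)\,Q_{0}(x')\quad \text{on }U\times U'.
\label{mult0}
\end{equation}
Choose bases $o,x_{1}$ of $U$ and $o,x_{1}'$ of $U'$, and consider the linear
map
\begin{equation*}
M^{q}\rightarrow \CC[s,s'],\qquad
P\mapsto P\bigl((o+sx_{1})\ast (o+s'x_{1}')\bigr).
\end{equation*}
Its kernel consists of the forms vanishing on $Y_{f}$. Since a general linear
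projection of $Y_{f}$ to $\PP^{2}$ is dominant, its rank is at least
$\binom{q+2}{2}$. The normalized forms therefore map onto an affine space of
dimension at least $\binom{q+2}{2}-1$. Those which satisfy (\ref{mult0}) map
to products $\alpha (s)\beta (s')$ of polynomials of degree at most $q$ with
constant term $1$, and such products depend on $2q$ parameters. So
(\ref{mult0}) defines a closed set of codimension at least
\begin{equation*}
\binom{q+2}{2}-1-2q=\binom{q}{2}.
\end{equation*}
Each of $Q_{1},\ldots ,Q_{r}$ satisfies at least one further condition. By
(\ref{count}), (\ref{numbers}) and (\ref{qbig}),
\begin{equation*}
c\geq r+\binom{q}{2}-(3n-1)\geq c+2.
\end{equation*}
This contradiction proves the lemma.
\end{proof}

\subsection{Finiteness of non-constant maps}

By Lemma \ref{genus}, a map of degree $e>0$ from a smooth projective curve of
genus $g$ to $X_{F}$ satisfies
\begin{equation}
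2g-2\geq (d-2n-\gamma )e\geq e.  \label{ah}
\end{equation}
So the next lemma completes the proof of Theorem \ref{MT}.

\begin{lemma}
\label{finite}Let $X$ be a closed subset of a projective space which contains
the image of no product map. Suppose that, for some $\varepsilon >0$, every
map of degree $e>0$ from a smooth projective curve of genus $g$ to $X$
satisfies $2g-2\geq \varepsilon e$. Then assertions ii) and iii) of Theorem
\ref{MT} hold for $X$.
\end{lemma}

\begin{proof}
Let $C$ be a smooth projective curve. The non-constant maps $C\rightarrow X$
have bounded degree, so they form a scheme of finite type. If there were
infinitely many, we would have a non-constant family of them,
\begin{equation*}
C\times C'\rightarrow X,
\end{equation*}
over a smooth connected curve $C'$. Its image is not a surface, so it is an
irreducible curve. This curve has geometric genus at least two by hypothesis,
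which contradicts the classical theorem of de Franchis.

Next suppose that a variety $V$ has an infinite sequence of distinct
non-constant rational maps $f_{i}$ to $X$. Since $\CC$ is uncountable, there
are points $p,p'\in V$ at which all the $f_{i}$ are defined, such that the
$f_{i}(p)$ are distinct and $f_{i}(p')\neq f_{i}(p)$ for all $i$. Join $p$ and
$p'$ by an irreducible curve. On its smooth projective model the $f_{i}$
induce infinitely many non-constant maps, which we have just excluded. This
proves ii).

Finally, suppose that $f:V\times V'\dashrightarrow X$ does not factor through
$V'$. Then $f(\cdot ,v')$ is non-constant for general $v'$. By ii) it is one
and the same map for a Zariski dense set of $v'$, and so $f$ factors through
$V$.
\end{proof}

\subsection{Proofs of the corollaries}

\begin{proof}[Proof of Corollary \ref{MC1}]
Part i) follows from Theorem \ref{MT}ii), and part ii) from repeated use of
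Theorem \ref{MT}iii). For iii), take a smooth projective family containing
every curve of genus $g$, over a base of finite type. By (\ref{ah}), the
relative scheme of non-constant maps to $X_{F}$ is of finite type. Its fibers
are finite, so their cardinalities are bounded.
\end{proof}

\begin{proof}[Proof of Corollary \ref{MC2}]
Choose a finite morphism $\rho :Z\rightarrow \PP^{n}$ with
$\rho ^{*}\mathcal{O}(1)=\mathcal{L}$, and a form $F\in M^{d}$ of defect $0$.
Embed $Z$ in a projective space by a power of $\mathcal{L}$. By Theorem
\ref{MT}i) and (\ref{ah}), the set $\rho ^{-1}(X_{F})$ satisfies the
hypotheses of Lemma \ref{finite} for some $\varepsilon >0$.

Let $k\subset \CC$ be a countable algebraically closed field over which $Z$,
$\mathcal{L}$ and the embedding are defined, and let
$\sigma \in H^{0}(\mathcal{L}^{d})$ be generic over $k$. Then
$\rho ^{*}F+t\sigma $ is also generic over $k$, as one sees from the highest
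power of $t$ in a polynomial relation. So a $k$-isomorphism
$\CC\rightarrow \KK$ carries the zero set of $\sigma $ to the zero set $X_{t}$
of $\rho ^{*}F+t\sigma $. It suffices to check the hypotheses of Lemma
\ref{finite} for $X_{t}$.

By Lemma \ref{limit}, a product map to $X_{t}$ would give a product map to
$\rho ^{-1}(X_{F})$ or a rational curve on it, and neither exists. A map of
degree $e>0$ from a curve of genus $g$ to $X_{t}$ has a stable limit in
$\rho ^{-1}(X_{F})$. The non-contracted components of this limit have degrees
$e_{i}$ and geometric genera $g_{i}$, with $\sum e_{i}=e$ and
$\sum g_{i}\leq g$. Therefore
\begin{equation*}
2g-2\geq \sum\nolimits_{i}(2g_{i}-2)\geq \varepsilon e. \qedhere
\end{equation*}
\end{proof}

\end{document}
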